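\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[font=small]{caption}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ER}{\ensuremath{\exists\mathbb R}}
\newcommand{\poly}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dep}{depth}

\title{The Art Gallery Theorem in Three Dimensions is Quadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Theta(n^2)$ guards are always sufficient and sometimes necessary to guard a polyhedron with $n$ edges.
A guard is a point of the polyhedron, and it sees another point if the segment between them stays in the polyhedron.
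Klee asked in 1973 how many guards a polygon with $n$ edges may need, and Chv\'atal showed that the answer is $\lfloor n/3\rfloor$.
For polyhedra, the known bounds have been $\Omega(n^{3/2})$, due to Seidel, and $O(n^2)$, due to Chazelle, since the 1980s.
We close this gap by constructing a polyhedron that contains $\Omega(n^2)$ points, no four of which can be seen by a single guard.
The polyhedron is homeomorphic to a ball, its vertices have polynomially bounded integer coordinates, and the bound survives small perturbations of the vertices.

The construction extends to higher dimensions.
For every $k\geq 2$, there are polyhedra of size $n$ in dimension $k(k+1)/2$ that need $\Omega(n^k)$ guards.
The same lower bound follows for convex decompositions and for binary space partitions, and it is superquadratic from dimension six on.
\end{abstract}

\tableofcontents

\section{Introduction}

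\subsection{The art gallery problem}

A \emph{polyhedron} in $\RR^d$ is a finite union of convex polytopes that forms a connected $d$-dimensional manifold with boundary.
Let $\poly$ be a polyhedron.
A point $g\in\poly$ \emph{sees} a point $w\in\poly$ when $\poly$ contains the segment $gw$.
A \emph{guard set} is a set of points of $\poly$, called \emph{guards}, that together see all of $\poly$.
Guards may stand anywhere in $\poly$.

There are two basic questions about guard sets.
The extremal question, which is the one Klee posed, asks how many guards a gallery of a given size may need.
The algorithmic question asks how hard it is to find the minimum for a given gallery.
For simple polygons, both have been answered.
Chv\'atal~\cite{chvatal} proved that the worst case is $\lfloor n/3\rfloor$ guards, and Abrahamsen, Adamaszek, and Miltzow~\cite{aam} proved that the decision problem is \ER-complete.
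Their hardness result carries over to three dimensions by taking prisms.
Chv\'atal's theorem does not, and in three dimensions even the order of magnitude of the answer has been unknown.

\subsection{Guarding polyhedra}

Let $g(n)$ be the largest number of guards needed by a polyhedron in $\RR^3$ with at most $n$ edges.
Fisk's proof~\cite{fisk} of Chv\'atal's theorem triangulates the polygon and places guards at some of its vertices.
This approach fails in space.
A polyhedron may have no triangulation on its own vertices, and guards at all of its vertices may leave parts of it unseen.

Seidel found polyhedra that need $\Omega(n^{3/2})$ guards; see O'Rourke~\cite[Chapter~10]{orourke}.
They are cubes crossed by three families of axis-parallel beams, which enclose $\Omega(n^{3/2})$ almost closed cells.
In the other direction, Chazelle~\cite{chazelle} showed that $O(n^2)$ convex pieces suffice to partition a polyhedron, and one guard suffices for each piece.
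Hence
\[
\Omega(n^{3/2})\leq g(n)\leq O(n^2).
\]
Paterson and Yao~\cite{py92} showed that Seidel's bound is tight for orthogonal polyhedra.
For general polyhedra, neither bound has, to our knowledge, been improved since the two were recorded in 1987.

\subsection{Our results and their implications}

We show that the upper bound is the correct one.

\begin{theorem}\label{thm:main}
We have $g(n)=\Theta(n^2)$.
The lower bound is attained by polyhedra that are homeomorphic to a ball and whose vertices have integer coordinates of absolute value $n^{O(1)}$.
\end{theorem}

The lower bound comes with a certificate: a set of $\Omega(n^2)$ \emph{witnesses} in the polyhedron, of which no point sees more than three.
It therefore also holds for the fractional relaxation of the problem.

A guard set is the same thing as a cover by star-shaped pieces.
Theorem~\ref{thm:main} thus says that, in the worst case, overlapping star-shaped pieces save only a constant factor over disjoint convex pieces.
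It also shows that guarding the interior can be as much more expensive than guarding the walls as the upper bound allows, since $O(n)$ guards at the vertices always see the whole boundary.
Finally, every algorithm that lists a guard set of a polyhedron, optimal or not, needs quadratic time in the worst case.

Our second result concerns higher dimensions.
We say that a polyhedron in $\RR^d$ has \emph{size} at most $n$ if its boundary is a union of at most $n$ simplices of dimension $d-1$ with pairwise disjoint relative interiors.
In $\RR^3$, a polyhedron with $n$ edges has size $O(n)$.

\begin{theorem}\label{thm:high}
Fix integers $k\geq 2$ and $d\geq k(k+1)/2$.
For all large $n$, there is a polyhedron in $\RR^d$ of size at most $n$, homeomorphic to a ball, that needs $\Omega(n^k)$ guards.
\end{theorem}

Thus a polyhedron can need $\Omega(n^3)$ guards in $\RR^6$ and $\Omega(n^4)$ guards in $\RR^{10}$, and the exponent grows at least like $\sqrt{2d}$.
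The same number of pieces is needed to cover or partition these polyhedra by convex sets.
We also obtain a lower bound for binary space partitions.

\begin{corollary}\label{cor:bsp}
Fix integers $k\geq2$ and $d\geq k(k+1)/2$.
For all large $n$, there is a set of at most $n$ simplices of dimension $d-1$ in $\RR^d$, with pairwise disjoint relative interiors, for which every binary space partition has $\Omega(n^k)$ cells.
\end{corollary}

For $d\geq4$ we do not match the known upper bound of $O(n^{d-1})$, and the correct exponent remains open.

\subsection{Related work}

O'Rourke's book~\cite{orourke} covers the classical art gallery theorems, and Viglietta's thesis~\cite{viglietta} treats guarding in three dimensions.
Much of the work on polyhedra uses stronger guards, such as whole edges, for which a linear number suffices~\cite{cano}.
On the algorithmic side, Stade~\cite{stade} showed that guarding only the boundary of a polygon is also \ER-hard, and \ER\ was recently placed in the counting hierarchy~\cite{meiburg,openai}.
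We do not use these complexity results.

Our construction builds on two earlier ones.
From Seidel's polyhedron we take the idea of interleaving families of parallel obstacles.
From Chazelle~\cite{chazelle} we take the idea of aligning obstacles with the two rulings of the surface $z=xy$.
Chazelle used this surface to prove that $\Omega(n^2)$ convex pieces are sometimes needed.
That argument gives no bound for guards, because a guard away from the surface can see many points that do not see each other.

A \emph{binary space partition} cuts $\RR^d$ recursively by hyperplanes until no open cell meets any of the given objects.
Its cells are open convex sets whose closures cover $\RR^d$.
We use the following theorem for the upper bound.

\begin{theorem}[Paterson and Yao~\cite{py90}]\label{thm:py}
For fixed $d\geq3$, any $n$ simplices of dimension $d-1$ in $\RR^d$ with pairwise disjoint relative interiors have a binary space partition with $O(n^{d-1})$ cells.
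\end{theorem}

This is tight for $d=3$.
See T\'oth~\cite{toth} for a survey.
We are not aware of an earlier superquadratic lower bound in a fixed dimension.
Disjoint boxes whose complement is hard to cover do occur in communication complexity~\cite{balodis}, where the dimension grows with the number of boxes.
Those constructions may also give superquadratic bounds in large fixed dimensions, but we have not seen this carried out.

\subsection{Overview of the paper and techniques}

We do not try to enclose the witnesses in cells.
Every witness will see points far away from it, but only in directions very close to two lines, and these lines are different for different witnesses.

The witnesses lie on the surface $z=xy$.
The obstacles are thin vertical plates, arranged in a constant number of layers above and below the surface.
Along a sight line from a witness, the height $z-xy$ is a quadratic function.
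In Section~\ref{sec:layers}, we show that the values of such a function at geometrically decreasing arguments cannot avoid all the even layers, nor all the odd ones.
In Section~\ref{sec:three}, we construct the polyhedron and prove Theorem~\ref{thm:main}.
In Section~\ref{sec:high}, we use one such surface for every pair of coordinates and prove Theorem~\ref{thm:high} and Corollary~\ref{cor:bsp}.
Section~\ref{sec:concluding} removes degeneracies and lists open problems.

\section{Layers and parabolas}\label{sec:layers}

\subsection{Notation}

Throughout the paper, $m\geq256$ is an integer.
The \emph{depth} of a real number $r\neq0$ is
\[
\dep(r):=-\log_m|r|,
\]
and $\dep(0):=\infty$.
Small numbers are thus deep.
Since $m\geq4^4$, multiplying a number by a factor in $[1/4,4]$ changes its depth by at most $1/4$.

\begin{definition}[layers and cores]\label{def:layer}
Let $u\geq1$ and $\sigma\geq0$ be integers.
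The set
\[
\{r\in\RR:\ 6\sigma u\leq\dep(r)\leq(6\sigma+5)u\}
\]
consists of a positive and a negative closed interval.
These are the two \emph{layers} with \emph{unit} $u$ and \emph{number} $\sigma$.
A layer is \emph{even} or \emph{odd} according to the parity of its number.
The corresponding \emph{core} is the interval of depths
\[
C(u,\sigma):=\left[(6\sigma+\tfrac12)u,\ (6\sigma+\tfrac92)u\right].
\]
\end{definition}

The following facts are immediate from the definition.

\begin{observation}\label{obs:layers}
\leavevmode
\begin{enumerate}
\item Every layer is contained in $[-1,1]$.
\item The layers with unit $u$ and number at most $\sigma$ are at distance at least $m^{-(6\sigma+5)u}$ from each other and from $0$.
\item If $\dep(r)$ is within $1/4$ of a point of $C(u,\sigma)$, then $r$ is in the interior of a layer with unit $u$ and number $\sigma$.
\end{enumerate}
\end{observation}

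\subsection{The profile of a parabola}

We first show that the depth of a quadratic function, sampled at geometrically decreasing arguments, grows at a steady pace.

\begin{lemma}\label{lem:profile}
Let $f(t):=ct-qt^2$ with $q\neq0$, and let $\theta>0$.
For $\ell\in\{2,\ldots,L\}$, let $t_\ell:=\theta m^{-\ell}(1+e_\ell)$, where $|e_\ell|\leq1/m$.
Define the \emph{profile}
\[
\psi(\ell):=\min\left\{\dep(c\theta)+\ell,\ \dep(q\theta^2)+2\ell\right\}.
\]
Then the following holds.
\begin{enumerate}
\item We have $1\leq\psi(\ell+1)-\psi(\ell)\leq2$ for all $\ell$.
\item We have $|\dep(f(t_\ell))-\psi(\ell)|\leq1/4$ for all $\ell\in\{2,\ldots,L\}$, with at most one exception.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property holds because $\psi$ is a minimum of linear functions with slopes $1$ and $2$.
If $c=0$, only the second function contributes.

Call $\ell$ \emph{exceptional} if $c\neq0$ and $1/2<|q|t_\ell/|c|<2$.
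Since $t_{\ell+1}/t_\ell<1/4$, at most one index is exceptional.
For any other index, the larger of the numbers $|c|t_\ell$ and $|q|t_\ell^2$ is at least twice the smaller.
Denote the larger one by $M$.
Then $M/2\leq|f(t_\ell)|\leq3M/2$.
Moreover, $M/m^{-\psi(\ell)}$ lies between $(1-1/m)^2$ and $(1+1/m)^2$, and hence in $[1/2,2]$.
It follows that $|f(t_\ell)|/m^{-\psi(\ell)}\in[1/4,4]$, which is the second property.
\end{proof}

A profile advances too slowly to jump over a core, and too quickly to stay between two cores of the same parity.

\begin{lemma}\label{lem:sweep}
Let $u\geq1$ be an integer, and let $J$ be a set of at least $16u+1$ consecutive integers.
Suppose that $\psi\colon J\to(0,T)$ increases by an amount in $[1,2]$ from each integer to the next.
For either parity, there is a number $\sigma\geq0$ of that parity with $6\sigma u<T$ such that $\psi(\ell)\in C(u,\sigma)$ for at least $2u$ consecutive integers $\ell\in J$.
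\end{lemma}

\begin{proof}
Let $\ell_0:=\min J$.
Let $\sigma$ be the smallest integer of the given parity for which $\alpha:=(6\sigma+\frac12)u$ is at least $\psi(\ell_0)$.
As $\psi(\ell_0)>0$, we have $\sigma\geq0$.
By minimality, $\alpha<\psi(\ell_0)+12u$, and therefore
\[
\psi(\ell_0)\leq\alpha<\alpha+4u<\psi(\ell_0)+16u\leq\psi(\ell_0+16u)<T.
\]
In particular, $6\sigma u<T$.
The core $C(u,\sigma)=[\alpha,\alpha+4u]$ contains the $2u$ disjoint intervals $[\alpha+2s,\alpha+2s+2)$, where $0\leq s<2u$.
Each of them contains a value of $\psi$, since $\psi$ increases by at most $2$ at a time.
The indices that $\psi$ maps into the core are consecutive because $\psi$ is increasing.
\end{proof}

\section{A polyhedron that needs quadratically many guards}\label{sec:three}

\subsection{Idea behind the construction}

Define the \emph{height} of a point by
\[
h(x,y,z):=z-xy.
\]
On a plane $x=\omega$ or $y=\omega$, the height is an affine function.
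The points of such a plane with height in a given interval therefore form a flat strip, which we use as an obstacle and call a \emph{plate}.
A plate in a plane $x=\omega$ and a plate in a plane $y=\omega'$ are disjoint whenever their height intervals are.
We give the even layers to the first kind of plates and the odd layers to the second kind, so that they are stacked like the logs of a cabin.

The witnesses are at height $0$, close to the points of a grid with spacing $1/m$.
On both sides of each grid line, we put plates at the distances $m^{-2},m^{-3},\ldots,m^{-18}$.
A sight line that leaves a witness and gets far in the $x$-direction crosses seventeen of these planes.
To avoid the plates, it must be outside the even layers at every crossing.
By Section~\ref{sec:layers}, this is only possible if it passes some of the planes below the deepest layer; see Figure~\ref{fig:profile}.

If we had used $z$ as the height, all horizontal sight lines would escape in this way, and a single guard at height $0$ would see every witness.
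The term $xy$ prevents this.
It bends the height along a sight line into a parabola, which reaches the layers unless the line is almost parallel to one of the planes $x=0$ and $y=0$.
A distant guard must therefore almost share its $x$-coordinate or its $y$-coordinate with the witness.
We shift the witnesses slightly, so that no two of them share a coordinate.

All the scales involved are bounded powers of $m$, so a constant number of layers suffices.
We thus use $O(m)$ plates for $(m-1)^2$ witnesses.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=0.6cm,y=-0.17cm]
\foreach \s in {6,18}{\fill[black!12] (1.5,\s) rectangle (18.5,{\s+5});}
\foreach \l in {2,...,18}{\foreach \s in {0,12,24}{\draw[very thick] (\l,\s)--(\l,{\s+5});}}
\draw[red,thick] (2,6)--(6,14)--(18,26);
\foreach \l in {2,...,6}{\fill[red] (\l,{2*\l+2}) circle (2pt);}
\foreach \l in {7,...,18}{\fill[red] (\l,{\l+8}) circle (2pt);}
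\foreach \s in {0,6,12,18,24}{\node[left] at (1.4,\s) {\small$\s$};}
\foreach \l in {2,6,10,14,18}{\node[above] at (\l,-0.5) {\small$\ell=\l$};}
\node[rotate=90] at (-0.3,14) {\small depth of the height};
\end{tikzpicture}
\caption{The planes crossed by a sight line, where plane $\ell$ is at distance about $m^{-\ell}$ from the witness.
The black segments are plates, which occupy the even layers.
The grey bands are the odd layers, which belong to the plates of the other direction.
The profile of the sight line is drawn in red.
Only the first five of the ten layer numbers are shown.}
\label{fig:profile}
\end{figure}

\subsection{Specification of the polyhedron}

Table~\ref{tab:parameters} lists the objects used in the construction.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|l|}
\hline
Name & Description/value\\
\hline
$B$ & the box $[-3,3]\times[-3,3]\times[-5,5]$\\
$h$ & the height $z-xy$\\
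$\Omega$ & the positions $i/m\pm m^{-\ell}$, where $1\leq i\leq m-1$ and $2\leq\ell\leq18$\\
$\LL_x$ & the ten layers with unit $1$ and number $0,2,4,6$, or $8$\\
$\LL_y$ & the ten layers with unit $1$ and number $1,3,5,7$, or $9$\\
$\gamma$ & $m^{-60}$, half the thickness of a brick\\
$\tau$ & $m^{-22}$, the tolerance for sharing a coordinate with a witness\\
\hline
\end{tabular}
\caption{The parameters of the three-dimensional construction.}
\label{tab:parameters}
\end{table}

The set $\Omega$ consists of $34(m-1)$ numbers in $(0,1)$, any two of which differ by at least $m^{-18}$.
We thicken the plates into \emph{bricks}.
For $\omega\in\Omega$, $I\in\LL_x$, and $I'\in\LL_y$, let
\begin{align*}
X(\omega,I)&:=\{(x,y,z):\ |x-\omega|\leq\gamma,\ \ -3\leq y\leq2,\ \ z-\omega y\in I\},\\
Y(\omega,I')&:=\{(x,y,z):\ |y-\omega|\leq\gamma,\ \ -3\leq x\leq2,\ \ z-\omega x\in I'\}.
\end{align*}
There are $680(m-1)$ bricks, and each is a parallelepiped.
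We define $\poly$ to be the closure of the set of points of $B$ that are in no brick.

\begin{lemma}\label{lem:polyhedron}
The bricks are pairwise disjoint, and none contains a point of height $0$.
The set $\poly$ is a polyhedron homeomorphic to a ball, with $8160(m-1)+12$ edges.
The coordinates of its vertices are integer multiples of $m^{-60}$.
\end{lemma}

\begin{proof}
At a point of $X(\omega,I)$, the height is $h=(z-\omega y)-(x-\omega)y$, which is within $3\gamma$ of $I$.
Likewise, the height is within $3\gamma$ of $I'$ on $Y(\omega,I')$.
By Observation~\ref{obs:layers}, the layers in use are at distance at least $m^{-59}>6\gamma$ from each other and from $0$.
Hence no brick contains a point of height $0$, and bricks with different layers are disjoint.
Two different bricks with the same layer are of the same kind and have different positions.
They are disjoint since $2\gamma<m^{-18}$.

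On every brick we have $|z|\leq4$.
The brick $X(\omega,I)$ therefore has one facet in the relative interior of the facet $y=-3$ of $B$, and the rest of it is in the interior of $B$.
The same holds for $Y(\omega,I')$ and the facet $x=-3$.
Removing a piecewise-linear ball that meets the boundary of a piecewise-linear manifold in a ball of codimension one is an elementary shelling, and it does not change the homeomorphism type~\cite[Chapter~3]{rs}.
So $\poly$ is a polyhedron homeomorphic to a ball.

The box and each brick contribute $12$ edges.
The positions are multiples of $m^{-18}$, the endpoints of the layers are multiples of $m^{-59}$, and $\gamma=m^{-60}$.
The last claim follows.
\end{proof}

\subsection{Placing the witnesses}

Number the pairs $(i,j)\in\{1,\ldots,m-1\}^2$ by the integers $\nu(i,j)\in\{1,\ldots,(m-1)^2\}$.
The \emph{witness} of the pair $(i,j)$ is the point $(x_0,y_0,x_0y_0)$, where
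\[
x_0:=\frac im+\nu(i,j)\,m^{-21},\qquad y_0:=\frac jm+\nu(i,j)\,m^{-21}.
\]
The shift $\nu(i,j)m^{-21}$ is positive and less than $m^{-19}$, so all coordinates of a witness are in $(0,1)$.
Witnesses have height $0$, and by Lemma~\ref{lem:polyhedron} they are interior points of $\poly$.

\begin{observation}\label{obs:witnesses}
The $x$-coordinates of two different witnesses differ by at least $m^{-21}>2\tau$, and so do their $y$-coordinates.
In at least one of these two coordinates, they differ by more than $1/(2m)$.
\end{observation}

\subsection{Blocking the view}

\begin{lemma}\label{lem:block}
Let $w$ be a witness, and let $g=w+(\Delta x,\Delta y,\Delta z)$ be a point of $B$.
If
\[
|\Delta x|\geq\frac1{4m}\quad\text{and}\quad|\Delta y|\geq\tau,
\]
then the segment $wg$ meets the interior of a brick.
The same holds with the roles of $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
Write $w=(x_0,y_0,x_0y_0)$ with $x_0=i/m+o$, where $0<o<m^{-19}$.
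Since $g\in B$, we have $|\Delta x|,|\Delta y|\leq4$ and $|\Delta z|\leq6$.
Let $p(t):=w+t(g-w)$.
The height along the segment is
\[
h(p(t))=ct-qt^2,\qquad\text{where}\quad c:=\Delta z-x_0\Delta y-y_0\Delta x\quad\text{and}\quad q:=\Delta x\,\Delta y.
\]
Note that $|c|\leq14$ and $q\neq0$.

\medskip\noindent\textbf{The crossings.}
Let $s\in\{-1,1\}$ be the sign of $\Delta x$, and let $\theta:=1/|\Delta x|\leq4m$.
For $2\leq\ell\leq18$, let $\omega_\ell:=i/m+sm^{-\ell}\in\Omega$.
The point $p(t)$ is on the plane $x=\omega_\ell$ when $t$ equals
\[
t_\ell:=\frac{\omega_\ell-x_0}{\Delta x}=\theta m^{-\ell}(1-s\,o\,m^\ell).
\]
We have $o\,m^\ell\leq1/m$, so Lemma~\ref{lem:profile} applies.
Moreover, $0<t_\ell\leq8/m\leq1/32$.
Hence $p(t_\ell)$ is on the segment $wg$, and its $y$-coordinate is in $(-2,2)$.

\medskip\noindent\textbf{The range of the profile.}
Let $\psi$ be the profile from Lemma~\ref{lem:profile}.
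We have
\[
|c\theta|\leq56m\qquad\text{and}\qquad\frac\tau4\leq|q\theta^2|=\frac{|\Delta y|}{|\Delta x|}\leq16m.
\]
The two upper bounds are less than $m^2$, so $\psi(\ell)>0$ for $\ell\geq2$.
The lower bound gives, for $\ell\leq18$,
\[
\psi(\ell)\leq\dep(q\theta^2)+2\ell\leq22+\tfrac14+36<59.
\]

\medskip\noindent\textbf{The brick.}
Apply Lemma~\ref{lem:sweep} with $u=1$, $J=\{2,\ldots,18\}$, and $T=59$.
We get an even number $\sigma\leq9$ and two indices $\ell$ with $\psi(\ell)\in C(1,\sigma)$.
At least one of them is not the exception of Lemma~\ref{lem:profile}.
For that index, Observation~\ref{obs:layers} shows that $h(p(t_\ell))$ is in the interior of a layer $I\in\LL_x$.
On the plane $x=\omega_\ell$, the height equals $z-\omega_\ell y$.
Thus $p(t_\ell)$ is an interior point of $X(\omega_\ell,I)$.

With $x$ and $y$ exchanged, we choose $\sigma$ odd and obtain an interior point of a brick $Y(\omega_\ell,I')$.
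\end{proof}

\begin{lemma}\label{lem:three}
No point of $\poly$ sees more than three witnesses.
\end{lemma}

\begin{proof}
Fix $g\in\poly$, and let $w$ be a witness seen by $g$.
The interiors of the bricks are disjoint from $\poly$.
By Lemma~\ref{lem:block}, the vector $(\Delta x,\Delta y,\Delta z):=g-w$ therefore satisfies one of the following conditions:
\begin{enumerate}
\item $|\Delta x|<\tau$,
\item $|\Delta y|<\tau$, or
\item $|\Delta x|<1/(4m)$ and $|\Delta y|<1/(4m)$.
\end{enumerate}
By Observation~\ref{obs:witnesses}, each condition holds for at most one witness.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, let $m$ be the largest integer with $8160(m-1)+12\leq n$.
By Lemma~\ref{lem:polyhedron}, the polyhedron $\poly$ has at most $n$ edges and is homeomorphic to a ball.
It contains $(m-1)^2$ witnesses, so by Lemma~\ref{lem:three}, every guard set has at least
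\[
\frac{(m-1)^2}{3}=\Omega(n^2)
\]
guards.
Scaling by $m^{60}$ makes all coordinates of the vertices integers of absolute value at most $5m^{60}$.

For the known upper bound, triangulate the boundary of a given polyhedron with $O(n)$ triangles and apply Theorem~\ref{thm:py}.
Each of the $O(n^2)$ cells lies either inside or outside the polyhedron, and the closures of the inner cells cover it.
These closures are convex, so one guard in each of them suffices.
\end{proof}

\section{Higher dimensions}\label{sec:high}

Fix $k\geq2$ and $d\geq k(k+1)/2$.
In this section, the constants hidden in the asymptotic notation depend on $k$ and $d$.

\subsection{Idea behind the construction}

We use a $k$-dimensional grid of witnesses and $k$ types of plates, where those of type $i$ lie in hyperplanes $x_i=\omega$.
To keep the types $i$ and $j$ apart, we spend a coordinate $z_{ij}$ and interleave them in the layers of the height $z_{ij}-x_ix_j$.
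This takes $k+\binom k2=k(k+1)/2$ coordinates in total.

A plate of type $i$ now blocks a sight line only if $k-1$ different heights are in the right layers at the same crossing.
We achieve this by giving the heights very different units.
The height with the largest unit stays in a suitable layer for many consecutive crossings.
Among those, we find a shorter run that also suits the next height, and so on.

\subsection{Specification of the polyhedron}

We name the coordinates of $\RR^d$ as follows.
There are coordinates $x_1,\ldots,x_k$, a coordinate $z_{ij}=z_{ji}$ for each pair $i\neq j$, and $d-k(k+1)/2$ \emph{spare} coordinates.
Let $B$ be the box in which $|z_{ij}|\leq5$ and all other coordinates are in $[-3,3]$.
Define the heights
\[
h_{ij}:=z_{ij}-x_ix_j.
\]

Assign to the pairs $\{i,j\}$ pairwise different units $u_{ij}=u_{ji}$ of the form $(k-1)12^r$, where $0\leq r<\binom k2$.
Let $U$ be the largest unit, and put
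\[
L:=16U+2,\qquad T:=3L+k+3,\qquad\tau:=m^{-(L+k+2)},\qquad\gamma:=m^{-(T+5U+1)}.
\]
Note that $U$, $L$, and $T$ do not depend on $m$.
For $i\neq j$, let $\LL_{ij}$ be the set of layers with unit $u_{ij}$ whose number $\sigma$ satisfies $6\sigma u_{ij}<T$ and is even if $i<j$ and odd if $i>j$.
Let $\Omega$ be the set of positions $a/m\pm m^{-\ell}$ for integers $1\leq a\leq m-1$ and $2\leq\ell\leq L$.

Let $i^+:=i+1$ for $i<k$, and $k^+:=1$.
For each type $i$, each position $\omega\in\Omega$, and each choice of layers $I_j\in\LL_{ij}$ for all $j\neq i$, we define a \emph{brick} by the conditions
\begin{itemize}
\item $|x_i-\omega|\leq\gamma$,
\item $-3\leq x_{i^+}\leq2$, and $|x_j|\leq2$ for $j\notin\{i,i^+\}$,
\item $z_{ij}-\omega x_j\in I_j$ for all $j\neq i$,
\item $|z_{jj'}|\leq4$ for all pairs $\{j,j'\}$ not containing $i$, and
\item all spare coordinates are in $[-2,2]$.
\end{itemize}
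Each brick is an affine image of a $d$-cube, and there are $O(m)$ bricks.
The \emph{plate} of a brick is its intersection with the hyperplane $x_i=\omega$.
As before, $\poly$ is the closure of the set of points of $B$ that are in no brick.

\begin{lemma}\label{lem:polyhedron-high}
The bricks are pairwise disjoint, and none contains a point at which all heights are $0$.
The set $\poly$ is a polyhedron of size $O(m)$ that is homeomorphic to a ball.
\end{lemma}

\begin{proof}
On a brick of type $i$, the height $h_{ij}$ is within $3\gamma$ of its layer $I_j$.
By Observation~\ref{obs:layers}, the layers in $\LL_{ij}\cup\LL_{ji}$ are at distance at least $m^{-(T+5U)}>6\gamma$ from each other and from $0$.
Hence $h_{ij}\neq0$ on the brick.
Since $\LL_{ij}$ and $\LL_{ji}$ have opposite parities, it also follows that bricks of different types are disjoint.
Two bricks of the same type differ in their position or in one of their layers.
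They are disjoint in both cases, as two positions differ by at least $m^{-L}>2\gamma$.

A brick of type $i$ has one facet in the relative interior of the facet $x_{i^+}=-3$ of $B$, and the rest of it is in the interior of $B$.
As in Lemma~\ref{lem:polyhedron}, it follows that $\poly$ is a polyhedron homeomorphic to a ball.

The facets of each brick can be cut into $O(1)$ simplices.
The holes that the bricks leave in the facet $x_{i^+}=-3$ of $B$ lie in the $O(m)$ disjoint slabs $|x_i-\omega|\leq\gamma$, with $O(1)$ holes in each.
We cut that facet along the boundaries of the slabs.
This gives $O(m)$ pieces of constant complexity, each of which can be cut into $O(1)$ simplices.
\end{proof}

Number the vectors $a\in\{1,\ldots,m-1\}^k$ by the integers $\nu(a)\in\{1,\ldots,(m-1)^k\}$.
The \emph{witness} of $a$ is the point with
\[
x_i:=\frac{a_i}m+\nu(a)\,m^{-(L+k+1)},\qquad z_{ij}:=x_ix_j,
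\]
and with all spare coordinates $0$.
The shift is positive and less than $m^{-(L+1)}$.
All heights vanish at a witness, so it is an interior point of $\poly$.
Two different witnesses differ by more than $2\tau$ in every coordinate $x_i$, and by more than $1/(2m)$ in at least one of them.

\subsection{Blocking the view}

We say that a segment is \emph{blocked} if it meets a plate at an interior point of the corresponding brick.

\begin{lemma}\label{lem:block-high}
Let $w$ be a witness, let $g\in B$, and let $\Delta_j:=x_j(g)-x_j(w)$.
Suppose that for some $i$, we have $|\Delta_i|\geq1/(4m)$ and $|\Delta_j|\geq\tau$ for all $j\neq i$.
Then the segment $wg$ is blocked.
\end{lemma}

\begin{proof}
Let $w$ be the witness of $a$, and write $x_i(w)=a_i/m+o$.
Let $p(t):=w+t(g-w)$, let $s$ be the sign of $\Delta_i$, and let $\theta:=1/|\Delta_i|\leq4m$.
For $2\leq\ell\leq L$, the point $p(t)$ is on the hyperplane $x_i=\omega_\ell:=a_i/m+sm^{-\ell}$ at time
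\[
t_\ell:=\theta m^{-\ell}(1-s\,o\,m^\ell).
\]
Here $o\,m^\ell\leq1/m$ and $0<t_\ell\leq1/32$.
Every coordinate of $w$ is in $[0,1)$ and differs from that of $g$ by at most $6$.
Hence every coordinate of $p(t_\ell)$ is in $(-2,2)$.
It remains to find an index $\ell$ such that, for all $j\neq i$, the height $h_{ij}(p(t_\ell))$ is in the interior of a layer of $\LL_{ij}$.

For $j\neq i$, we have $h_{ij}(p(t))=c_jt-q_jt^2$, where $|c_j|\leq14$ and $q_j=\Delta_i\Delta_j\neq0$, by the same calculation as in Lemma~\ref{lem:block}.
Let $\psi_j$ be the profile of this function.
As before, $|c_j\theta|\leq56m$ and $\tau/4\leq|q_j\theta^2|\leq16m$.
For $2\leq\ell\leq L$, it follows that
\[
0<\psi_j(\ell)\leq(L+k+2)+\tfrac14+2L<T.
\]

We process the indices $j\neq i$ in order of decreasing unit $u_{ij}$, and maintain a set $J$ of consecutive integers.
Initially, $J:=\{2,\ldots,L\}$, which has $16U+1$ elements.
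To process $j$, we apply Lemma~\ref{lem:sweep} to $\psi_j$ on $J$, with the unit $u:=u_{ij}$ and the parity of $\LL_{ij}$.
We replace $J$ by a set of $2u$ consecutive elements on which $\psi_j$ stays in the core of a layer of $\LL_{ij}$.
The next unit $u'$ is at most $u/12$, so $2u\geq24u'\geq16u'+1$ and the lemma can be applied again.

At the end, $J$ has at least $2(k-1)\geq k$ elements.
Each of the $k-1$ profiles has at most one exception in Lemma~\ref{lem:profile}, so some $\ell\in J$ is an exception for none of them.
By Observation~\ref{obs:layers}, this index has the required property.
\end{proof}

\begin{lemma}\label{lem:few}
For every $g\in B$, there are at most $k+1$ witnesses $w$ for which $wg$ is not blocked.
\end{lemma}

\begin{proof}
Suppose that $wg$ is not blocked.
By Lemma~\ref{lem:block-high}, either $|\Delta_i|<1/(4m)$ for all $i$, or $|\Delta_j|<\tau$ for some $j$.
The first case occurs for at most one witness.
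The second occurs for at most one witness for each of the $k$ values of $j$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
By Lemma~\ref{lem:polyhedron-high}, we can choose $m=\Theta(n)$ so that $\poly$ has size at most $n$.
A blocked segment is not contained in $\poly$.
By Lemma~\ref{lem:few}, each guard therefore sees at most $k+1$ of the $(m-1)^k$ witnesses, and $\Omega(n^k)$ guards are needed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bsp}]
Cut each plate into $(d-1)!$ simplices, and choose $m=\Theta(n)$ so that there are at most $n$ simplices in total.
Consider a cell $C$ of a binary space partition of these simplices, and suppose that its closure contains a witness.
Witnesses are interior points of $B$, so $C$ contains a point $g\in B$.
Let $w$ be any witness in the closure of $C$.
Since $C$ is open and convex, it contains all of the segment $wg$ except possibly $w$.
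Neither $C$ nor $w$ meets a plate, so $wg$ is not blocked.
By Lemma~\ref{lem:few}, the closure of $C$ contains at most $k+1$ witnesses.
The closures of the cells cover all witnesses, so there are at least $(m-1)^k/(k+1)$ cells.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\subsection{Removing degeneracies}

The polyhedron $\poly$ of Section~\ref{sec:three} has many coplanar vertices and parallel faces, but the lower bound does not depend on them.
Triangulate its boundary without adding vertices, and move each vertex by at most $\delta$.
For small $\delta$, the result bounds a polyhedron with $O(m)$ edges that is homeomorphic to a ball and contains all the witnesses.
We claim that for all sufficiently small $\delta$, no point of such a polyhedron sees four witnesses.

Otherwise there are perturbed polyhedra $\poly_1,\poly_2,\ldots$ that converge to $\poly$ in the Hausdorff distance, and points $g_r\in\poly_r$ that see four witnesses each.
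By passing to a subsequence, we may assume that the four witnesses are always the same and that $g_r$ converges to a point $g$.
Since $\poly$ is closed, it contains the four limit segments.
Then $g$ sees four witnesses in $\poly$, contradicting Lemma~\ref{lem:three}.
Hence $\Omega(n^2)$ guards can be necessary even for polyhedra with triangular faces and vertices in general position.

\subsection{Open problems}

The main remaining question is the exponent in dimension $d\geq4$.
By Theorems~\ref{thm:high} and~\ref{thm:py}, it lies between $\lfloor(\sqrt{8d+1}-1)/2\rfloor$ and $d-1$.
These bounds agree for $d=3$.
Our construction spends one coordinate on each pair of types of plates, and we do not know whether this is necessary.
Can a polyhedron in $\RR^4$ need superquadratically many guards?
Does the exponent grow linearly with $d$?

We have made no attempt to optimize the constant in Theorem~\ref{thm:main}, and it is very small.
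An exact analogue of Chv\'atal's $\lfloor n/3\rfloor$ remains to be found.

Finally, the visibility regions of our witnesses overlap, although no point is in more than three of them.
Can a polyhedron with $n$ edges contain $\Omega(n^2)$ points with pairwise disjoint visibility regions?

\begin{thebibliography}{99}

\bibitem{aam}
Mikkel Abrahamsen, Anna Adamaszek, and Tillmann Miltzow.
\newblock The art gallery problem is $\exists\mathbb R$-complete.
\newblock \emph{Journal of the ACM}, 69(1):4:1--4:70, 2022.
\newblock Conference version in STOC 2018; arXiv:1704.06969.

\bibitem{balodis}
Kaspars Balodis, Shalev Ben-David, Mika G\"o\"os, Siddhartha Jain, and Robin Kothari.
\newblock Unambiguous DNFs and Alon--Saks--Seymour.
\newblock In \emph{62nd IEEE Symposium on Foundations of Computer Science (FOCS 2021)}.

\bibitem{cano}
Javier Cano, Csaba D. T\'oth, Jorge Urrutia, and Giovanni Viglietta.
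\newblock Edge guards for polyhedra in three-space.
\newblock \emph{Computational Geometry}, 104, 2022.

\bibitem{chazelle}
Bernard Chazelle.
\newblock Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm.
\newblock \emph{SIAM Journal on Computing}, 13(3):488--507, 1984.

\bibitem{chvatal}
V\'aclav Chv\'atal.
\newblock A combinatorial theorem in plane geometry.
\newblock \emph{Journal of Combinatorial Theory, Series B}, 18:39--41, 1975.

\bibitem{fisk}
Steve Fisk.
\newblock A short proof of Chv\'atal's watchman theorem.
\newblock \emph{Journal of Combinatorial Theory, Series B}, 24:374, 1978.

\bibitem{meiburg}
Alex Meiburg.
\newblock $\exists\mathbb R\subseteq\mathsf{CH}$.
\newblock Preprint, arXiv:2610.10514, 2026.

\bibitem{openai}
OpenAI.
\newblock Existential--universal real sentences in the counting hierarchy.
\newblock Preprint, \texttt{github.com/openai/math}, 2026.

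\bibitem{orourke}
Joseph O'Rourke.
\newblock \emph{Art Gallery Theorems and Algorithms}.
\newblock Oxford University Press, 1987.

\bibitem{py90}
Michael S. Paterson and F. Frances Yao.
\newblock Efficient binary space partitions for hidden-surface removal and solid modeling.
\newblock \emph{Discrete \& Computational Geometry}, 5:485--503, 1990.

\bibitem{py92}
Michael S. Paterson and F. Frances Yao.
\newblock Optimal binary space partitions for orthogonal objects.
\newblock \emph{Journal of Algorithms}, 13(1):99--113, 1992.

\bibitem{rs}
Colin P. Rourke and Brian J. Sanderson.
\newblock \emph{Introduction to Piecewise-Linear Topology}.
\newblock Springer, 1972.

\bibitem{stade}
Jack Stade.
\newblock The point-boundary art gallery problem is $\exists\mathbb R$-hard.
\newblock In \emph{41st International Symposium on Computational Geometry (SoCG 2025)}.

\bibitem{toth}
Csaba D. T\'oth.
\newblock Binary space partitions: recent developments.
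\newblock In \emph{Combinatorial and Computational Geometry}, volume 52 of \emph{MSRI Publications}. Cambridge University Press, 2005.

\bibitem{viglietta}
Giovanni Viglietta.
\newblock \emph{Guarding and Searching Polyhedra}.
\newblock PhD thesis, University of Pisa, 2012.

\end{thebibliography}

\end{document}
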